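\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks[4]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Sch}{\mathfrak{S}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\lin}{\mathrm{lin}}
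\newcommand{\jD}{\langle D\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[Hyperbolic systems with random H\"older coefficients]{Almost sure well-posedness for hyperbolic systems with random H\"older coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35L45, 35L15, 35R05, 35R60, 60H25}
\keywords{Hyperbolic systems, wave equation, non-Lipschitz coefficients, random media, probabilistic well-posedness.}

\begin{abstract}
We consider linear hyperbolic systems of constant multiplicity on $\T^d$, including the wave equation, whose coefficients are random and only H\"older continuous, of order $\alpha$, in space and time. For $\alpha>\frac12$ we prove that the Cauchy problem is almost surely well-posed in Sobolev spaces, with an arbitrarily small loss of derivatives, and with no loss for each fixed datum. The exponent $\frac12$ cannot be lowered. For deterministic coefficients, well-posedness fails for every $\alpha<1$. The proof rests on Schatten norm bounds for the propagator, which follow from a self-improving inequality across scales.
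\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the Cauchy problem for the linear hyperbolic system
\begin{equation}\label{sys}
\left\{
\begin{aligned}
\partial_tw&=\sum_{j=1}^d\partial_j\big(A_j(X)w\big)+F,\\
w(0)&=w_{\mathrm{in}},
\end{aligned}
\right.
\end{equation}
on the torus $\T^d=(\R/2\pi\Z)^d$. Here the $A_j$ are smooth matrix functions, and $X=X(t,x)$ is a random field that is H\"older continuous and no better. The main example is the wave equation on a rough random spacetime. We show that \eqref{sys} is almost surely well-posed as soon as the H\"older exponent exceeds $\frac12$, and that this threshold is sharp.

For deterministic coefficients, H\"older continuity of any order $\alpha<1$ guarantees neither existence \cite{CDS} nor uniqueness \cite{CJS}, and the Sobolev theory stops near log-Lipschitz regularity. It is natural to ask whether these pathologies occur for the standard random models of a rough medium. For the scalar continuity equation, Colombo, Hess-Childs and Rowan \cite{CHR} recently found the threshold $\frac12$ by following characteristics. To our knowledge the question has remained open for the wave equation and for systems with coefficients rough in both $t$ and $x$. In that setting the characteristic flow involves the gradient of the coefficients, which is not a function.

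\subsection{Setup and the main theorem}
We first describe the systems and the random fields. Earlier work is discussed in Section \ref{review}.

\subsubsection{Systems and coefficients}
Let $A_j\in C^\infty(\R^m;\C^{n\times n})$ and $A(y,\xi)=\sum_j\xi_jA_j(y)$. We always assume that the system is \emph{hyperbolic with constant multiplicities}. This means that for $y\in\R^m$ and $\xi\neq0$,
\begin{equation}\label{spec}
A(y,\xi)=\sum_{k=1}^\kappa\lambda_k(y,\xi)\pi_k(y,\xi),\qquad \pi_k\pi_l=\delta_{kl}\pi_k,\qquad\sum_k\pi_k=\Id,
\end{equation}
where the eigenvalues $\lambda_1<\dots<\lambda_\kappa$ are real, and $\lambda_k,\pi_k$ are smooth. They are homogeneous in $\xi$, of degrees $1$ and $0$ respectively. No symmetry is assumed.

The letters $K,L,M$ always denote elements of $\{1,2,4,\dots\}$.

\begin{df}\label{field}
Let $0<\alpha<1$. A \emph{multiscale field of order $\alpha$} is a sum $X=\sum_LX_L$ of independent smooth random fields $X_L:\R\times\T^d\to\R^m$ with the following properties.
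\begin{enumerate}
\item There are deterministic constants $C_\gamma$ such that $|\partial_{t,x}^\gamma X_L|\le C_\gamma L^{|\gamma|-\alpha}$ for all $L$ and all multi-indices $\gamma$.
\item For $L\ge2$ we have $\E X_L(t,x)=0$. Moreover there is an integer $\rho\ge1$ such that, for all $L\ge 2$ and $t\in\R$, the restrictions of $X_L$ to the times $(-\infty,t]$ and $[t+\rho/L,\infty)$ are independent.
\end{enumerate}
\end{df}

Thus the part of the medium at length scale $1/L$ has amplitude $L^{-\alpha}$, and it renews itself in the time that a wave needs to cross that length. This is a version of the ``refreshing'' model of \cite{CHR}. We assume neither stationarity nor decorrelation in space. The field $X_1$ may be deterministic, so the coefficients may also depend smoothly on $(t,x)$.

The matrices $A_j(X)$ belong to $C^\alpha_{t,x}$, so they multiply $H^s=H^s(\T^d;\C^n)$ for $|s|<\alpha$. For $w\in L^1([0,T];H^s)$ the equation in \eqref{sys} therefore makes sense in distributions. If $F\in L^1([0,T];H^s)$ it forces $w\in C([0,T];H^{s-1})$, which gives a meaning to the initial condition. We write $w^M$ for the classical solution obtained by replacing $X$ with $X_{\le M}=\sum_{L\le M}X_L$.

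\subsubsection{The main theorem}
\begin{thm}\label{main}
Let $X$ be a multiscale field of order $\alpha\in(\frac12,1)$. Fix $T>0$, $\varepsilon>0$ and $|s|<\alpha-\frac12$. There are an event $\Sigma$ of probability one and a random variable $C_*$, with finite moments of all orders, such that the following hold.
\begin{enumerate}
\item On $\Sigma$, for every $w_{\mathrm{in}}\in H^{s+\varepsilon}$ and every $F\in L^2([0,T];H^{s+\varepsilon})$, the functions $w^M$ converge in $C([0,T];H^s)$ to a solution $w$ of \eqref{sys}, and
\begin{equation}\label{mainest}
\sup_{0\le t\le T}\|w(t)\|_{H^s}\le C_*\big(\|w_{\mathrm{in}}\|_{H^{s+\varepsilon}}+\|F\|_{L^2H^{s+\varepsilon}}\big).
\end{equation}
\item On $\Sigma$, solutions of \eqref{sys} are unique in $L^1([0,T];H^s)$.
\item For each deterministic $w_{\mathrm{in}}\in H^s$ and $F=0$, there is almost surely a solution $w\in C([0,T];H^s)$, and for every $p<\infty$,
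\[
\E\sup_{0\le t\le T}\|w(t)\|_{H^s}^p\le C_p\|w_{\mathrm{in}}\|_{H^s}^p.
\]
\end{enumerate}
\end{thm}

The event $\Sigma$ does not depend on the data. In particular, the data in (1) and the competing solutions in (2) may depend on the whole medium in an arbitrary way.

The basic Gaussian model is not bounded as in Definition \ref{field}, but it can be reduced to that case.

\begin{thm}\label{gauss}
Let $\alpha\in(\frac12,1)$, and let the components of $X$ be independent centered Gaussian fields on $\R\times\T^d$ with covariance operator $(1-\partial_t^2-\Delta)^{-\alpha-\frac{d+1}2}$. Then the existence and uniqueness statements of Theorem \ref{main} hold, and \eqref{mainest} holds with an almost surely finite $C_*$.
\end{thm}

Below $\frac12$ the conclusion fails in the strongest way, even when the coefficient depends on time only.

\begin{thm}\label{sharp}
Let $0<\alpha<\frac12$. There are a scalar multiscale field $X=X(t)$ of order $\alpha$ with $|X|\le\frac12$, and a deterministic $u_1\in C^\infty(\T^d)$, such that almost surely the problem
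\[
\partial_t^2u=(1+X)\Delta u,\qquad u(0)=0,\qquad\partial_tu(0)=u_1
\]
has no solution in $C^1([0,T];\mathcal D'(\T^d))$ for any $T>0$.
\end{thm}

We record the application to the wave equation. Let $g^{\mu\nu}(y)$, $0\le\mu,\nu\le d$, be smooth, real and symmetric, with $g^{00}>0$ and $(-g^{jk})_{1\le j,k\le d}$ positive definite. Put $\partial_0=\partial_t$ and $\varpi=\sum_\nu g^{0\nu}(X)\partial_\nu u$.

\begin{cor}\label{wave}
Let $X$ be as in Theorem \ref{main} or Theorem \ref{gauss}, and let $s,\varepsilon,T$ be as above. Almost surely, for all initial values of $(u,\varpi)$ in $H^{1+s+\varepsilon}\times H^{s+\varepsilon}$, the equation
\[
\sum_{\mu,\nu}\partial_\mu\big(g^{\mu\nu}(X)\partial_\nu u\big)=0
\]
has a unique solution with $(u,\varpi)\in C([0,T];H^{1+s}\times H^s)$. For each fixed datum in the energy space $H^1\times L^2$, there is almost surely a unique solution that is continuous in the energy space.
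\end{cor}

\begin{proof}
Let $w=(\nabla u,\varpi)$, and let $S(y)$ be the positive definite matrix of the quadratic form $(\varpi-\sum_jg^{0j}\partial_ju)^2/g^{00}-\sum_{j,k}g^{jk}\partial_ju\,\partial_ku$ in $w$. The equation becomes \eqref{sys} with
\[
A(y,\xi)=J(\xi)S(y),\qquad J(\xi)=\begin{pmatrix}0&\xi\\ \xi^{\mathsf T}&0\end{pmatrix}.
\]
This matrix is similar to $S^{1/2}JS^{1/2}$. By Sylvester's law of inertia it has one positive eigenvalue, one negative eigenvalue and a kernel of dimension $d-1$. So \eqref{spec} holds. Conversely, given $w$, we recover $u$ by integrating the last component of $S(X)w$ in time.
\end{proof}

\begin{rem}
The theorems also cover Maxwell's equations $\partial_tD=\operatorname{curl}(B/\mu)$, $\partial_tB=-\operatorname{curl}(D/\epsilon)$ with positive scalar $\epsilon(X)$ and $\mu(X)$, where each eigenvalue is double. They cover the continuity equation as well. In that scalar case we claim no priority for uniqueness; see \cite{CHR}.
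\end{rem}

\begin{rem}
We do not decide the endpoint $\alpha=\frac12$, nor whether $\varepsilon$ can be removed from \eqref{mainest}. The hypothesis of constant multiplicities is used in an essential way. The field in Theorem \ref{sharp} is not Gaussian.
\end{rem}

\subsection{A review of previous results}\label{review}
\subsubsection{Deterministic coefficients}
Hurd and Sattinger \cite{HS} proved well-posedness of the wave equation in the energy space for coefficients that are Lipschitz in time, and gave counterexamples with discontinuous coefficients. Colombini, De Giorgi and Spagnolo \cite{CDS} treated coefficients depending only on $t$. They showed that log-Lipschitz regularity gives a finite loss of derivatives, while for H\"older coefficients smooth data need not produce a distributional solution. Colombini, Jannelli and Spagnolo \cite{CJS} constructed examples of non-uniqueness.

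For coefficients depending on $t$ and $x$, the log-Lipschitz theory is due to Colombini and Lerner \cite{CL} and Colombini and M\'etivier \cite{CM}. Colombini, Del Santo, Fanelli and M\'etivier treated Zygmund coefficients \cite{CDFM1} and systems \cite{CDFM2}. All these regularity classes are contained in $C^\alpha$ for every $\alpha<1$. Within a H\"older class, Ghisi and Gobbino \cite{GG1} showed that severe loss of derivatives is \emph{generic} in the sense of Baire; see also their survey \cite{GG2}. Theorem \ref{main} shows that for $\alpha>\frac12$ the probabilistic notion of typicality gives the opposite answer.

\subsubsection{Random coefficients}
The asymptotic theory of waves in random media \cite{BPR,FGPS} studies limits in which a weak medium varies on a small scale. Existence of solutions is not at issue there. Hyperbolic systems perturbed by Brownian motion in time can be handled by stochastic calculus; see for instance \cite{Ab}. For random fields with rough paths, Karaka\v{s}evi\'c, Oberguggenberger and Schwarz \cite{KOS} point out that the classical theory does not apply, and they solve one-dimensional systems in Colombeau algebras of generalized functions.

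The work closest to ours is \cite{CHR}. For autonomous multiscale velocity fields of order $\alpha>\frac12$, it proves uniqueness of trajectories away from the zero set. For divergence-free fields with a small zero set, it deduces uniqueness of bounded solutions of the continuity equation. It also gives counterexamples below $\frac12$, and analogous results for fields that decorrelate in time. The argument uses nonlinear Young integrals along trajectories.

\subsection{Difficulties and the strategy}
The discussion in this subsection is heuristic.

\subsubsection{The exponent $\frac12$}
The time derivative of the energy contains first derivatives of the coefficients, so the scale $L$ contributes a term of size $L^{1-\alpha}$. Over a time window of length $1/L$ it changes the energy by $L^{-\alpha}$. If the $L$ windows in a unit interval contribute with independent signs, their total is $L^{\frac12-\alpha}$. The solution also reacts to $X_L$ within each window. This should produce a bias $L^{-2\alpha}$ per window, and $L^{1-2\alpha}$ in total. Both totals are summable over dyadic $L$ exactly when $\alpha>\frac12$.

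\subsubsection{Failure of perturbation theory}
The difficulty is to bound the bias. In one window, $X_L$ shifts the phase of a wave of frequency $|\xi|$ by about $|\xi|L^{-1-\alpha}$. At high frequency the solution is therefore not close to one that is independent of $X_L$. Quadratic quantities should be insensitive to this phase, as in geometric optics. However, the rays are bent by all the finer scales $K>L$, and these exert forces $K^{1-\alpha}$ that grow without bound. So we can use neither an expansion of the solution in the coefficients nor a parametrix.

\subsubsection{Fresh observables}
We never follow a ray for longer than one window. Call an operator \emph{fresh} at scale $L$ if it has mean zero given the other scales and the past of $X_L$. Let $\mu(L)$ measure the largest bias of a quadratic form defined by a fresh operator of order zero. We transport such an operator back to the beginning of its window, along straight lines determined by the coarser scales. There its mean vanishes exactly. The errors caused by a finer scale $K$ turn out to be fresh operators at scale $K$. This gives
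\[
\mu_N(L)\lesssim L^{-\alpha}+L^{-1}\sum_{K>L}K^{1-\alpha}\mu_{N-3}(K),
\]
where $N$ counts derivatives of the symbol. By interpolation, $\mu_{N-3}\lesssim\mu_N^\vartheta$ with $\vartheta$ close to $1$, and the inequality closes when $\alpha>\frac12$. Only principal symbols need to be transported, because an operator of order $-1$ does not see the large phases.

We run this argument for the propagator, measured in Schatten norms of arbitrarily high index. This is what gives a single exceptional set for all data, at the price of $\varepsilon$ derivatives.

Several ingredients are borrowed. The correction of a quadratic form is a variant of the perturbed test function method \cite{BPR,FGPS}. The splitting into a martingale and a smaller conditional mean is the mechanism behind L\^e's stochastic sewing lemma \cite{Le}. Smoothing operators are used to trade derivatives of a test function for powers of the scale in \cite{BG}. The independence of a coarse-scale propagator from the next scale is exploited in random data problems by Bringmann \cite{Br} and by Deng, Nahmod and Yue \cite{DNY}. The latter paper also estimates such random propagators in the operator and Hilbert--Schmidt norms, which are the two ends of the scale of norms used here.

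\subsection{Notations and choice of parameters}\label{notation}
We write $X_{<L}=X_{\le L/2}$ for $L\ge2$, and similarly for other sums over scales. We use the following $\sigma$-algebras:
\begin{itemize}
\item $\cG_{\le L}$ is generated by the fields $X_K$ with $K\le L$, and $\cG_{<L}=\cG_{\le L/2}$;
\item $\cF_\sigma$ is generated by all the $X_K$, restricted to times $t\le\sigma$;
\item $\cH_{L,\sigma}$ is generated by $\cF_\sigma$ and all the fields $X_K$ with $K\neq L$.
\end{itemize}
The norm of an operator on $L^2$ is $\|\cdot\|$, and $O(c)$ denotes an operator with norm $\lesssim c$. For operators $Q$ and $\cA$ we put $\{Q,\cA\}=Q\cA+\cA^*Q$. For a family $B=(B_1,\dots,B_d)$ of matrix functions, $\partial\cdot B$ is the operator $w\mapsto\sum_j\partial_j(B_jw)$. A function $B$ has \emph{size $c$ at scale $L$} if $|\partial_{t,x}^\gamma B|\lesssim_\gamma cL^{|\gamma|}$ for all $\gamma$.

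Fix a smooth $\chi:\R^d\to[0,1]$ that vanishes for $|\xi|\le1$ and equals $1$ for $|\xi|\ge2$, and let $\chi_L=\chi(\cdot/L)$. Given $|s|<\alpha-\frac12$, we set
\begin{equation}\label{param}
\beta=\alpha-|s|>\tfrac12,\qquad\ell=\rho+2,\qquad\vartheta=1-\frac3{N-N_0}.
\end{equation}
Here $N_0=N_0(d)$ comes from Lemma \ref{calc}, and the integer $N>N_0+3$ is so large that $\beta(1+\vartheta)>1$. Implicit constants may depend on these parameters, on $d,A,C_\gamma,T,\varepsilon$, and on the moment $p$. They never depend on the scales, on the realization of $X$, or on the rank $r$ introduced below.

Section \ref{prelim} collects the symbolic calculus. In Section \ref{structure} we decompose the energy by scales and reduce the a priori bound to an averaging estimate, Proposition \ref{key}, which is proved in Section \ref{proofkey}. Theorem \ref{main} is proved in Section \ref{wp}, and Theorems \ref{gauss} and \ref{sharp} in Section \ref{examples}.

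\section{Symbols, operators and norms}\label{prelim}
\subsection{Calculus at scale $L$}
Let $\Lambda_L(\xi)=(1+|\xi|^2/L^2)^{1/2}$, and denote the corresponding Fourier multiplier by the same letter. The class $S_L^k$ of matrix symbols on $\T^d\times\R^d$ has the seminorms
\[
\|q\|_{S_L^k,N}=\max_{|\gamma|+|\gamma'|\le N}\ \sup_{x,\xi}\ L^{|\gamma'|-|\gamma|}\Lambda_L(\xi)^{|\gamma'|-k}\,|\partial_x^\gamma\partial_\xi^{\gamma'}q(x,\xi)|,
\]
and $\Op(q)w=\sum_{\xi\in\Z^d}q(x,\xi)\widehat w(\xi)e^{ix\cdot\xi}$. For a time-dependent symbol we put
\[
|q|_{L,N}=\sup_t\big(\|q(t)\|_{S_L^0,N}+L^{-1}\|\partial_tq(t)\|_{S_L^0,N}\big).
\]
We need two norms for operators, one for order $0$ and one for order $-1$:
\[
[P]_L=\max_{|a|\le2}\|\Lambda_L^aP\Lambda_L^{-a}\|,\qquad\tn{R}_L=\|\Lambda_LR\|+\|R\Lambda_L\|.
\]
Both are invariant under adjoints, and
\begin{equation}\label{normprop}
\tn{PR}_L+\tn{RP}_L\lesssim[P]_L\tn{R}_L,\qquad[P]_K\lesssim[P]_L\quad\text{for }K\ge L.
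\end{equation}
The second bound follows from $\Lambda_K^a\sim1+(L/K)^a\Lambda_L^a$ for $a\ge0$, and by duality for $a<0$.

\begin{lem}\label{calc}
There is $N_0=N_0(d)$ with the following property. Let $q,q'\in S_L^0$ and $h\in S_L^{-1}$ have seminorms of order $N_0$ at most $1$. Let $B$ have size $1$ at scale $L$, and put $b=\sum_j\xi_jB_j$.
\begin{enumerate}
\item We have $[\Op(q)]_L+\tn{\Op(h)}_L\lesssim1$.
\item We have $\tn{\Op(q)\Op(q')-\Op(qq')}_L+\tn{\Op(q)^*-\Op(q^*)}_L\lesssim1$. The bound improves to $\lesssim\eta$ if $L^{-1}\nabla_xq$ and $L^{-1}\nabla_xq'$ have seminorms of order $N_0$ at most $\eta$.
\item We have
\begin{align}
\{\Op(q),\partial\cdot B\}&=\Op\big(i(qb-b^*q)+\Gamma(q,B)\big)+R(q,B),\label{comm0}\\
\{\Op(h),\partial\cdot B\}&=\Op\big(i(hb-b^*h)\big)+R'(h,B),\label{comm1}
\end{align}
where $R$ and $R'$ are bilinear over $\R$, $\tn{R}_L+\tn{R'}_L\lesssim L$, and
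\[
\Gamma(q,B)=\sum_{j,l}\partial_{\xi_l}(\xi_jq)\,\partial_lB_j-\sum_jB_j^*\,\partial_jq.
\]
\end{enumerate}
\end{lem}

\begin{proof}
The dilation $x\mapsto Lx$ turns $S_L^k$ into the standard class $S_{1,0}^k$, with uniform seminorms. So (1) and (2) are the standard Sobolev bounds and the first-order composition and adjoint formulas \cite[Section 18.1]{Ho}. These hold for periodic symbols with constants independent of the period. Each remainder in (2) contains an $x$-derivative of a symbol. For (3), note that
\[
(\partial\cdot B)^*\Op(q)=-\Op\Big(ib^*q+\sum_jB_j^*\partial_jq\Big)
\]
exactly. Then expand $\Op(i\xi_jq)B_j$ to second order, using $\xi_jq\in LS_L^1$. For $h$, expand to first order.
\end{proof}

To treat the Sobolev scale and the adjoint equation together, we let $\cA(B)$ be either one of the operators
\begin{equation}\label{twoops}
\sum_j\jD^s\partial_jB_j\jD^{-s},\qquad\sum_j\jD^{1+s}B_j\partial_j\jD^{-1-s}.
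\end{equation}

\begin{lem}\label{conj}
Let $|s|<\frac12$, and let $B$ have size $1$ at scale $L$. Then
\[
\cA(B)=\partial\cdot B+\Op(z(B))+R(B),
\]
where $z$ and $R$ are linear in $B$, $|z(B)|_{L,N}\lesssim L$ and $\tn{R(B)}_L\lesssim L^{1+|s|}$. Moreover $\|\jD^{-1}\cA(B)\|\lesssim L^{|s|}$.
\end{lem}

\begin{proof}
In both cases $\cA(B)=\sum_jm_j(D)B_jm_j'(D)$, where $m_jm_j'=i\xi_j$, $|m_j|\le\langle\xi\rangle^{1+s}$ and $|m_j'|\le\langle\xi\rangle^{-s}$. The operator $\partial\cdot B$ has this form with $s=0$. We have $\chi_Lm_j\in L^{1+s}S_L^{1+s}$ and $\chi_Lm_j'\in L^{-s}S_L^{-s}$. So the composition formula gives $\chi_L(D)\cA(B)\chi_L(D)=\Op(i\chi_L^2b+z_1)+R_1$, with $z_1\in LS_L^0$ and $\tn{R_1}_L\lesssim L$. The principal term cancels when we subtract the same formula for $\partial\cdot B$.

Each remaining block has a factor $1-\chi_L(D)$, which absorbs any power of $\Lambda_L$. We have $|m_j|\lesssim L^{1+s}\Lambda_L^2$ and $|m_j'|\lesssim L^{\max(-s,0)}\Lambda_L$, and $\|\Lambda_L^aB_j\Lambda_L^{-a}\|\lesssim_a1$. Hence these blocks have $\tn{\cdot}_L\lesssim L^{1+|s|}$. Finally, $\|\jD^sB_j\jD^{-s}\|\lesssim L^{|s|}$ by interpolation between $s=0$ and $s=\pm1$.
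\end{proof}

\begin{lem}\label{moll}
For $0<\eta\le1$ there is a linear map $J_\eta$ on symbols such that
\[
\|J_\eta q\|_{S_L^0,N}\lesssim\eta^{-3}\|q\|_{S_L^0,N-3},\qquad\|q-J_\eta q\|_{S_L^0,N_0}\lesssim\eta^{N-3-N_0}\|q\|_{S_L^0,N-3}.
\]
\end{lem}

\begin{proof}
Cut $q$ smoothly into pieces on which $\Lambda_L(\xi)\sim2^j$. In the variables $(Lx,\xi/(2^jL))$ the seminorms of such a piece are ordinary $C^N$ norms. In these variables, convolve the piece with the $\eta$-dilate of a fixed smooth kernel. The kernel should have small support, integral $1$, and vanishing moments of orders $1,\dots,N$.
\end{proof}

\subsection{Smooth systems and matrix martingales}
The system \eqref{spec} has the microlocal symmetrizer $\sum_k\pi_k^*\pi_k$. With smooth coefficients it is therefore well-posed in every Sobolev space, with constants controlled by finitely many derivatives of the coefficients \cite[Chapter 7]{Me}. After rescaling, this gives the following. If $Y$ has size $1$ at scale $L$, then the propagator $U^0$ of $\partial_t=\partial\cdot A(Y)$ satisfies
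\begin{equation}\label{classical}
\|\Lambda_L^aU^0(t,t')\Lambda_L^{-a}\|\lesssim1\qquad\text{for }a\in\{0,-1\}\text{ and }|t-t'|\le\ell/L.
\end{equation}

Let $\|V\|_{\Sch_p}=(\operatorname{tr}(V^*V)^{p/2})^{1/p}$ be the Schatten norm. For random $V$ put $\|V\|_p=(\E\|V\|_{\Sch_p}^p)^{1/p}$. Conditional expectations contract $\|\cdot\|_p$, and H\"older's inequality gives
\begin{equation}\label{holder}
\|V^*PV'\|_p\le c\,\|V\|_{2p}\|V'\|_{2p}\qquad\text{if }\|P\|\le c\text{ almost surely}.
\end{equation}
We also use the inequality of Ricard and Xu \cite{RX}. For $p\ge2$, every sequence of martingale differences $d_j$ with values in the $r\times r$ matrices satisfies
\begin{equation}\label{mart}
\Big\|\sum_jd_j\Big\|_p^2\le(p-1)\sum_j\|d_j\|_p^2.
\end{equation}

\section{Structure of the energy: fresh observables}\label{structure}
In this section and the next we assume that $X_L=0$ for $L>M$. All estimates will be uniform in $M$.

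\subsection{The decomposition}
Let $B_{\le L}=(A_j(X_{\le L}))_{1\le j\le d}$. Put $B_L=B_{\le L}-B_{<L}$ for $L\ge2$, and let $B_1=B_{\le1}$ for the coarsest scale. From now on a subscript on $B$ denotes a scale. At scale $L$:
\begin{itemize}
\item $B_{\le L}$ has size $1$, and its first derivatives in $(t,x)$ have size $L^{1-\alpha}$;
\item $B_L$ has size $L^{-\alpha}$;
\item for $L\ge2$, $B_L-B_L^\lin$ has size $L^{-2\alpha}$, where $B_L^\lin=A'(X_{<L})X_L$.
\end{itemize}
The same is true for any other smooth function of $X$. Put $\cA=\cA(B_{\le M})$ and $Z_L=\cA(B_L)-\partial\cdot B_L$. Lemma \ref{conj} gives $\|Z_L\|+\|Z_{\le L}\|\lesssim L^{1-\beta}$. Since $\cA-\partial\cdot B_{<L}=Z_{<L}+\sum_{K\ge L}\cA(B_K)$ and $\|\Lambda_L^{-1}\jD\|\lesssim L$, it also gives
\begin{equation}\label{weak}
\|\Lambda_L^{-1}(\cA-\partial\cdot B_{<L})\|\lesssim L^{1-\beta}\qquad(L\ge2).
\end{equation}

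For a time-dependent operator $Q$ define
\[
\cD Q=\partial_tQ+\{Q,\cA\},\qquad\cD_{\le L}Q=\partial_tQ+\{Q,\cA(B_{\le L})\}.
\]
If $\partial_tw=\cA w$, then $\partial_t(w^*Qw)=w^*(\cD Q)w$.

\begin{df}
A \emph{linear observable at scale $K$ with $N'$ derivatives} is a family $P(t)=\Op(e(t))+R(t)$ such that $|e|_{K,N'}\lesssim1$ and $\tn{R(t)}_K\lesssim1$. We also require that, for each $t$, both $e(t)$ and $R(t)$ are continuous real-linear functions of $(X_K(t,\cdot),\partial_tX_K(t,\cdot))$ with $\cG_{<K}$-measurable coefficients.
\end{df}

The next lemma extends a quadratic form adapted to the coarse medium to one adapted to the whole medium. It also identifies the errors.

\begin{lem}\label{extend}
Let $L\ge2$ and $N'\ge N_0$. Let $f_1,\dots,f_\kappa$ be $\cG_{\le L}$-measurable symbols with $L^{-j}\|\partial_t^jf_k\|_{S_L^0,N'+1}\lesssim1$ for $0\le j\le2$, and put
\[
\Phi(y)=\sum_k\pi_k(y,\xi)^*f_k(t,x,\xi)\,\pi_k(y,\xi).
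\]
Let $\varphi_0$ be a $\cG_{\le L}$-measurable symbol with $|\varphi_0|_{L,N_0}\lesssim1$ that equals $\Phi(X_{<L})$ for $|\xi|\ge L$. Define
\[
Q_{<L}=\Op(\varphi_0),\qquad Q_K=\Op\big(\chi_K\cdot(\Phi(X_{\le K})-\Phi(X_{<K}))\big),\qquad Q=Q_{<L}+\sum_{K\ge L}Q_K.
\]
Then $\|Q_K\|\lesssim K^{-\alpha}$, and
\begin{equation}\label{decomp}
\cD Q=\cD_{<L}Q_{<L}+\sum_{K\ge L}E_K,\qquad\|E_K\|\lesssim K^{1-\beta}.
\end{equation}
For $K>L$ we have $E_K=K^{1-\beta}P_K+O(K^{1-2\beta})$, where $P_K$ is a linear observable at scale $K$ with $N'$ derivatives.
\end{lem}

\begin{proof}
Let $Q_{\le K}$ and $Q_{<K}$ denote the partial sums of $Q$. We take
\begin{equation}\label{defE}
E_K=\cD_{\le K}Q_{\le K}-\cD_{<K}Q_{<K}=\partial_tQ_K+\{Q_K,\cA(B_{\le K})\}+\{Q_{<K},\cA(B_K)\},
\end{equation}
so that the sum in \eqref{decomp} telescopes. Put
\[
\varphi=\chi_K\Phi(X_{<K}),\qquad\psi=\chi_K\cdot(\Phi(X_{\le K})-\Phi(X_{<K})),\qquad\psi^\lin=\chi_K\Phi'(X_{<K})X_K.
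\]
These are supported in $|\xi|\ge K\ge L$, so they belong to $S_K^0$. The symbols $\varphi$, $\psi$ and $\psi-\psi^\lin$ have sizes $1$, $K^{-\alpha}$ and $K^{-2\alpha}$, and each time derivative costs a factor $K$. Hence $[Q_K]_K\lesssim K^{-\alpha}$, and $[Q_{<K}]_K\lesssim1$ by \eqref{normprop}.

By induction on $K$, the symbol of $Q_{<K}$ equals $\Phi(X_{<K})$ for $|\xi|\ge K$. Therefore
\[
Q_{<K}=\Op(\varphi)+Q^\flat,\qquad Q^\flat=Q_{<K}(1-\chi_K(D)),
\]
and $\|\Lambda_K^aQ^\flat\Lambda_K^{a'}\|\lesssim1$ for $|a|,|a'|\le2$. In particular $\tn{Q^\flat}_K\lesssim1$, and $\tn{\{Q^\flat,\partial\cdot B\}}_K\lesssim K$ for any $B$ of size $1$ at scale $K$. Since $\{Q_K,Z_{\le K}\}=O(K^{1-2\beta})$, we get
\begin{multline*}
E_K=\Op(\partial_t\psi)+\{\Op(\psi),\partial\cdot B_{\le K}\}+\{\Op(\varphi),\partial\cdot B_K\}\\
+\{Q^\flat,\partial\cdot B_K\}+\{Q_{<K},Z_K\}+O(K^{1-2\beta}).
\end{multline*}

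Apply \eqref{comm0} to the second and third terms. Let $a=A(X_{<K},\xi)$ and $a'=A(X_{\le K},\xi)$. The terms of order one add up to $i$ times
\[
\big((\varphi+\psi)a'-a'^*(\varphi+\psi)\big)-(\varphi a-a^*\varphi).
\]
Both brackets vanish, because $\Phi(y)A(y,\xi)=\sum_k\lambda_k\pi_k^*f_k\pi_k=A(y,\xi)^*\Phi(y)$ for every $y$.

All the remaining terms are bounded operators, of size $K^{1-\beta}$. In them we replace $\psi$ by $\psi^\lin$, $B_K$ by $B_K^\lin$, and $B_{\le K}$ by $B_{<K}$. Each replacement costs $O(K^{1-2\beta})$. Let $z=z(B_K^\lin)$ be as in Lemma \ref{conj}. By Lemma \ref{calc}(2) and \eqref{normprop}, we obtain $E_K=K^{1-\beta}(\Op(e_K)+R_K)+O(K^{1-2\beta})$, with $\tn{R_K}_K\lesssim1$ and
\[
K^{1-\beta}e_K=\partial_t\psi^\lin+\Gamma(\psi^\lin,B_{<K})+\Gamma(\varphi,B_K^\lin)+\varphi z+z^*\varphi.
\]
This expression contains at most one derivative of the $f_k$, so $|e_K|_{K,N'}\lesssim1$. Both $e_K$ and $R_K$ are linear in $(X_K(t),\partial_tX_K(t))$. When $K>L$ their coefficients are $\cG_{<K}$-measurable.
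\end{proof}

\subsection{The a priori bounds}
Fix $p\ge2$ and a deterministic linear map $\Theta:\C^r\to C^\infty(\T^d;\C^n)\subset L^2$. Let $w(t):\C^r\to L^2$ solve
\begin{equation}\label{opeq}
\partial_tw=\cA w,\qquad w(0)=\Theta.
\end{equation}
Up to conjugation by a Fourier multiplier, this is a smooth hyperbolic system. So $w$ is smooth, $w(t)$ is $\cF_t$-measurable, and $w$ obeys deterministic bounds that depend on $M$.

\begin{prop}\label{apriori}
Uniformly in $M$ and $r$, we have
\[
\E\sup_{0\le t\le T}\|w(t)\|_{\Sch_{2p}}^{2p}\lesssim\|\Theta\|_{\Sch_{2p}}^{2p}.
\]
\end{prop}

For $0<t_*\le T$ put
\[
\cE=\cE(t_*)=\sup_{0\le t\le t_*}\|w(t)\|_{2p}^2<\infty.
\]
A \emph{window} is an interval $W_{L,\sigma}=[\sigma,\sigma+\ell/L]$ with $L\ge2$.

\begin{df}
A random symbol or operator is \emph{$(L,\sigma)$-fresh} if it is $\cG_{\le L}$-measurable and its conditional expectation given $\cH_{L,\sigma}$ is zero.
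\end{df}

Freshness is preserved by continuous linear operations with $\cG_{<L}$-measurable coefficients. If the coefficients are only $\cH_{L,\sigma}$-measurable, the conditional expectation is still zero. The main estimate of the paper is the following.

\begin{prop}[Averaging estimate]\label{key}
Let $W=W_{L,\sigma}\subset[0,t_*]$ be a window.
\begin{enumerate}
\item If $R$ is $(L,\sigma)$-fresh and $\tn{R}_L\le1$, then for $t\in W$,
\[
\big\|\E[w(t)^*Rw(t)\,|\,\cF_\sigma]\big\|_p\lesssim L^{-\beta}\cE.
\]
\item Let $q(t)$, $t\ge\sigma$, be $(L,\sigma)$-fresh symbols that vanish for $t\ge\sigma+\ell/L$, with $|q|_{L,N}\le1$. Then
\[
\Big\|\E\Big[\int_Ww^*\Op(q)w\,dt\,\Big|\,\cF_\sigma\Big]\Big\|_p\lesssim L^{-1-\beta}\cE.
\]
\end{enumerate}
\end{prop}

Without freshness, \eqref{holder} gives these bounds with $\beta$ replaced by $0$.

We will apply the proposition to linear observables as follows. Choose $0\le\theta\in C_c^\infty((-1,1))$ with $\sum_{j\in\Z}\theta(t-j)=1$. Given $K$, put
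\begin{equation}\label{windows}
\theta_j(t)=\theta(Kt-j),\qquad\sigma_j=(j-1-\rho)/K.
\end{equation}
Then $\theta_j$ is supported in $[\sigma_j+\rho/K,\sigma_j+\ell/K]$. On this interval $X_K$ and $\partial_tX_K$ have mean zero and are independent of $\cH_{K,\sigma_j}$. So if $\Op(e)+R$ is a linear observable at scale $K$, then $\theta_je$ and $\theta_jR$ are $(K,\sigma_j)$-fresh. Given an interval $I$, we call $j$ \emph{interior} if $W_{K,\sigma_j}\subset I$. Only a bounded number of the other $\theta_j$ are nonzero somewhere on $I$.

\subsection{The proof of Proposition \ref{apriori}: reduction to the averaging estimate}\
\smallskip

\emph{Step 1: the energy.} We apply Lemma \ref{extend} with $f_k=\Id$, $N'=N$, a large constant $L=L_0$, and
\[
\varphi_0=\chi_{L_0/2}\Phi(X_{<L_0})+(1-\chi_{L_0/2})\Id.
\]
Since $\Phi=\sum_k\pi_k^*\pi_k\ge\kappa^{-1}$, the symbol $q=(\varphi_0-(2\kappa)^{-1})^{1/2}$ is Hermitian and bounded in $S_{L_0}^0$. Also $L_0^{-1}\nabla_xq$ has seminorms $\lesssim L_0^{-\alpha}$. By Lemma \ref{calc}(2) and the bound for $Q_K$,
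\[
Q=(2\kappa)^{-1}+\Op(q)^*\Op(q)+O(L_0^{-\alpha}).
\]
Fix $L_0$ so that $\operatorname{Re}Q=(Q+Q^*)/2\ge(4\kappa)^{-1}$. The matrix $Y(t)=w^*(\operatorname{Re}Q)w$ is then comparable to $w^*w$ as a quadratic form. Hence $\|Y(t)\|_{\Sch_p}\sim\|w(t)\|_{\Sch_{2p}}^2$.

\emph{Step 2: increments of the energy.} We claim that for $I=[t',t'']\subset[0,t_*]$ of length $\delta\le1$,
\begin{equation}\label{incr}
\|Y(t'')-Y(t')\|_p\lesssim\delta^\beta\cE(t_*).
\end{equation}
We integrate \eqref{decomp}. The operator $\cD_{<L_0}Q_{<L_0}$ is bounded, since its principal symbol vanishes for $|\xi|\ge L_0$. Together with $E_{L_0}$ it contributes $\lesssim\delta\cE$. The scales $K\le1/\delta$ contribute $\lesssim\sum_{K\le1/\delta}\delta K^{1-\beta}\cE\lesssim\delta^\beta\cE$.

Now let $K>\max(L_0,1/\delta)$, and write
\[
\int_Iw^*E_Kw\,dt=\sum_jI_j,\qquad I_j=\int_I\theta_j\,w^*E_Kw\,dt.
\]
There are $\lesssim K\delta$ nonzero terms, and $\|I_j\|_p\lesssim K^{-\beta}\cE$. For interior $j$, Lemma \ref{extend} and Proposition \ref{key} give
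\[
\|\E[I_j\,|\,\cF_{\sigma_j}]\|_p\lesssim K^{-2\beta}\cE.
\]
By \eqref{defE}, the operator $E_K(t)$ is $\cF_t$-measurable, so $I_j$ is $\cF_{\sigma_{j+\ell}}$-measurable. Hence the matrices $I_j-\E[I_j\,|\,\cF_{\sigma_j}]$ form a martingale difference sequence along each residue class of $j$ modulo $\ell$. By \eqref{mart},
\[
\Big\|\int_Iw^*E_Kw\,dt\Big\|_p\lesssim\big((K\delta)^{1/2}K^{-\beta}+\delta K^{1-2\beta}\big)\cE.
\]
The first term on the right also covers the indices that are not interior. Since $\beta>\frac12$, the sum over $K>1/\delta$ is $\lesssim\delta^\beta\cE$. This proves \eqref{incr}.

\emph{Step 3: conclusion.} By Step 1 and \eqref{incr}, we have $\cE(t_1+\delta)\lesssim\cE(t_1)+\delta^\beta\cE(t_1+\delta)$. For a fixed small $\delta$ the last term can be absorbed. Iterating, we get $\cE(T)\lesssim\|\Theta\|_{\Sch_{2p}}^2$. Now \eqref{incr} says that $Y$ is H\"older continuous of order $\beta$ with values in $L^p(\Omega;\Sch_p)$, and $\beta p>1$. Kolmogorov's criterion, whose constant does not depend on the Banach space, gives $\E\sup_t\|Y(t)\|_{\Sch_p}^p\lesssim\|\Theta\|_{\Sch_{2p}}^{2p}$. \qed

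\section{Proof of the averaging estimate}\label{proofkey}
Throughout this section $W=W_{L,\sigma}\subset[0,t_*]$, and ``fresh'' means $(L,\sigma)$-fresh unless another scale is specified.

\subsection{Operators of order $-1$}
We prove Proposition \ref{key}(1). Let $U^0$ be the propagator of $\partial_t=\partial\cdot B_{<L}$, and let $w^0(t)=U^0(t,\sigma)w(\sigma)$. This is $\cH_{L,\sigma}$-measurable. Since $\cF_\sigma\subset\cH_{L,\sigma}$, freshness gives
\[
\E[w^0(t)^*Rw^0(t)\,|\,\cF_\sigma]=0.
\]
By Duhamel's formula,
\[
w(t)-w^0(t)=\int_\sigma^tU^0(t,t')(\cA-\partial\cdot B_{<L})w(t')\,dt'.
\]
Put $V=\Lambda_L^{-1}(w-w^0)(t)$. By \eqref{classical} and \eqref{weak}, we have $\|V\|_{2p}\lesssim L^{-\beta}\cE^{1/2}$ and $\|w^0(t)\|_{2p}\lesssim\cE^{1/2}$. The claim now follows from \eqref{holder} and the identity
\[
w^*Rw-(w^0)^*Rw^0=V^*(\Lambda_LR)w+(w^0)^*(R\Lambda_L)V.
\]

\subsection{The corrector}
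We next write a fresh operator of order zero as an exact derivative, up to acceptable errors and linear observables at finer scales.

\begin{lem}\label{corrector}
Let $q$ be as in Proposition \ref{key}(2). There are bounded operators $G(t)$, $t\in W$, such that $G(\sigma+\ell/L)=0$, $\E[G(\sigma)\,|\,\cH_{L,\sigma}]=0$, and
\begin{equation}\label{corr}
\cD G=\Op(q)+R+L^{-1}\sum_{K>L}K^{1-\beta}P_K+O(L^{-\beta}).
\end{equation}
Here $R(t)$ is fresh with $\tn{R(t)}_L\lesssim1$, and $P_K$ is a linear observable at scale $K$ with $N-3$ derivatives.
\end{lem}

\begin{proof}
Let $\widetilde q=\chi_Lq$. The operator $\Op(q-\widetilde q)$ is fresh and has $\tn{\cdot}_L\lesssim1$, so it can be included in $R$. In this proof $a=A(y,\xi)$, $A_j$, $\lambda_k$, $\pi_k$ and $v_k=\nabla_\xi\lambda_k$ are all evaluated at $y=X_{<L}(t,x)$. They are $\cG_{<L}$-measurable. Their first derivatives in $(t,x)$ cost only a factor $L^{1-\alpha}$, rather than $L$.

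\emph{Step 1: the diagonal blocks.} For $t\in W$ define
\[
f_k(t,x,\xi)=-\int_t^\infty\widetilde q\big(t',\,x-(t'-t)v_k(t,x,\xi),\,\xi\big)\,dt'.
\]
These symbols are fresh and supported in $|\xi|\ge L$. Only times $t'-t\le\ell/L$ contribute, and $v_k$ is homogeneous of degree $0$ in $\xi$. So the chain rule gives
\begin{equation}\label{fbound}
L^{-j}\|\partial_t^jf_k\|_{S_L^0,N-2}\lesssim L^{-1}\qquad(0\le j\le2).
\end{equation}
Differentiating under the integral sign, we find
\begin{equation}\label{transport}
(\partial_t-v_k\cdot\nabla_x)f_k-\widetilde q=\int_t^\infty(t'-t)\,\nabla_x\widetilde q\cdot(\partial_t-v_k\cdot\nabla_x)v_k\,dt'.
\end{equation}
The right side has size $L^{-2}\cdot L\cdot L^{1-\alpha}=L^{-\alpha}$ in $S_L^0$.

Let $\varphi_0=\sum_k\pi_k^*f_k\pi_k$, and build $Q$ from $f_k$ and $\varphi_0$ as in Lemma \ref{extend}. By \eqref{fbound}, that lemma applies to $LQ$ with $N'=N-3$. The term $K=L$ in \eqref{decomp}, and the errors $O(K^{1-2\beta})$ for $K>L$, contribute $O(L^{-\beta})$ after division by $L$. So does $\{\Op(\varphi_0),Z_{<L}\}$. Since $\varphi_0a=a^*\varphi_0$, formula \eqref{comm0} gives
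\[
\cD Q=\Op\big(\partial_t\varphi_0+\Gamma(\varphi_0,B_{<L})\big)+R(\varphi_0,B_{<L})+L^{-1}\sum_{K>L}K^{1-\beta}P_K+O(L^{-\beta}).
\]
The operator $R(\varphi_0,B_{<L})$ is fresh and has $\tn{\cdot}_L\lesssim1$.

In the first symbol on the right, each term in which a derivative in $(t,x)$ falls on $\pi_k$ or on $B_{<L}$ has size $L^{-\alpha}$. What remains is the fresh symbol
\[
\mathfrak m=\sum_l\pi_l^*(\partial_tf_l)\pi_l-\sum_{j,l}A_j^*\pi_l^*(\partial_jf_l)\pi_l.
\]
Differentiate $a\pi_k=\lambda_k\pi_k$ in $\xi_j$ and multiply by $\pi_k$ on the left. This gives $\pi_kA_j\pi_k=(\partial_{\xi_j}\lambda_k)\pi_k$, and therefore
\[
\pi_k^*\,\mathfrak m\,\pi_k=\pi_k^*\big((\partial_t-v_k\cdot\nabla_x)f_k\big)\pi_k.
\]
By \eqref{transport}, each diagonal block $\pi_k^*(\widetilde q-\mathfrak m)\pi_k$ has size $L^{-\alpha}$ in $S_L^0$.

\emph{Step 2: the off-diagonal blocks.} Define the fresh symbol
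\[
h=\sum_{k\neq l}\frac{\pi_k^*(\widetilde q-\mathfrak m)\pi_l}{i(\lambda_l-\lambda_k)},\qquad\text{so that}\qquad i(ha-a^*h)=\sum_{k\ne l}\pi_k^*(\widetilde q-\mathfrak m)\pi_l.
\]
It is supported in $|\xi|\ge L$, and $|\lambda_l-\lambda_k|\gtrsim|\xi|$. Hence $Lh$ and $\partial_th$ are bounded in the seminorm of order $N-3\ge N_0$ of $S_L^{-1}$. In particular $\tn{\Op(h)}_L\lesssim L^{-1}$. With \eqref{weak} this gives
\[
\{\Op(h),\cA-\partial\cdot B_{<L}\}=O(L^{-\beta}).
\]
By \eqref{comm1},
\[
\cD\Op(h)=\Op\big(i(ha-a^*h)\big)+\Op(\partial_th)+R'(h,B_{<L})+O(L^{-\beta}).
\]
The second and third operators on the right are fresh and have $\tn{\cdot}_L\lesssim1$.

\emph{Step 3: conclusion.} Take $G=Q+\Op(h)$. By Steps 1 and 2, $\mathfrak m+i(ha-a^*h)$ differs from $\widetilde q$ by a symbol of size $L^{-\alpha}$. This proves \eqref{corr}.

At time $\sigma+\ell/L$ the symbols $\widetilde q$ and $f_k$ vanish identically, and so do $Q$ and $h$. At time $\sigma$ the operator $G$ is linear in $q$. Its coefficients depend only on $X_{<L}$ and on the functions $X_K(\sigma,\cdot)$, so they are $\cH_{L,\sigma}$-measurable. Thus $\E[G(\sigma)\,|\,\cH_{L,\sigma}]=0$.
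\end{proof}

\subsection{The recursion over scales}
We prove Proposition \ref{key}(2). For $N'\ge N_0$, let $\mu_{N'}(L)$ be the least constant such that
\[
\Big\|\E\Big[\int_{W_{L,\sigma}}w^*\Op(q)w\,dt\,\Big|\,\cF_\sigma\Big]\Big\|_p\le\mu_{N'}(L)\,L^{-1}\cE.
\]
This is required for all windows $W_{L,\sigma}\subset[0,t_*]$ and all $q$ as in the proposition, now normalized by $|q|_{L,N'}\le1$. By \eqref{holder} we have $\mu_{N'}(L)\lesssim1$. If $L>M$ then $\cG_{\le L}\subset\cH_{L,\sigma}$, so every fresh symbol vanishes and $\mu_{N'}(L)=0$. We must show that $\mu_N(L)\lesssim L^{-\beta}$.

\emph{Step 1: the recursion.} Let $G$ be given by Lemma \ref{corrector}. Since $w(\sigma)$ is $\cH_{L,\sigma}$-measurable,
\[
\E\Big[\int_Ww^*(\cD G)w\,dt\,\Big|\,\cF_\sigma\Big]=-\E\big[w(\sigma)^*G(\sigma)w(\sigma)\,\big|\,\cF_\sigma\big]=0.
\]
Insert \eqref{corr}. By part (1) of the proposition, $R$ contributes $\lesssim L^{-1-\beta}\cE$. The error $O(L^{-\beta})$ contributes the same amount.

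For $K>L$, decompose $P_K$ by the partition \eqref{windows} on the interval $W$. There are $\lesssim K/L$ interior indices, and for these $\sigma_j\ge\sigma$. So we may first condition on $\cF_{\sigma_j}$. We then use the definition of $\mu_{N-3}(K)$ for the symbol of $\theta_jP_K$, and part (1) at scale $K$ for its remainder. Each of the boundedly many other indices contributes $\lesssim K^{-1}\cE$. Thus
\[
\Big\|\E\Big[\int_Ww^*P_Kw\,dt\,\Big|\,\cF_\sigma\Big]\Big\|_p\lesssim\Big(\frac{\mu_{N-3}(K)+K^{-\beta}}{L}+\frac1K\Big)\cE.
\]
Multiply by $L^{-1}K^{1-\beta}$ and sum over $K>L$. Since $\beta>\frac12$, we obtain
\begin{equation}\label{rec}
\mu_N(L)\lesssim L^{-\beta}+L^{-1}\sum_{K>L}K^{1-\beta}\mu_{N-3}(K).
\end{equation}

\emph{Step 2: recovering the derivatives.} The map $J_\eta$ of Lemma \ref{moll} is deterministic and does not act on $t$. It therefore preserves freshness and the support in time, and it commutes with $\partial_t$. Given $q$ with $|q|_{K,N-3}\le1$, we estimate $J_\eta q$ by $\mu_N(K)$. We estimate $q-J_\eta q$ by Lemma \ref{calc}(1) and \eqref{holder}. This gives
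\[
\mu_{N-3}(K)\lesssim\eta^{-3}\mu_N(K)+\eta^{N-3-N_0}\qquad(0<\eta\le1).
\]
Optimizing in $\eta$ yields $\mu_{N-3}(K)\lesssim\mu_N(K)^\vartheta$, with $\vartheta$ as in \eqref{param}.

\emph{Step 3: closing the estimate.} Let $\mu_*=\max_LL^\beta\mu_N(L)$. This is finite, because only $L\le M$ contribute. Since $\beta(1+\vartheta)>1$, inequality \eqref{rec} gives
\[
L^\beta\mu_N(L)\lesssim1+\mu_*^\vartheta L^{\beta-1}\sum_{K>L}K^{1-\beta-\beta\vartheta}\lesssim1+\mu_*^\vartheta.
\]
As $\vartheta<1$, it follows that $\mu_*\lesssim1$, uniformly in $M$. This completes the proof of Proposition \ref{key}, and hence of Proposition \ref{apriori}. \qed

\section{Well-posedness and convergence}\label{wp}
We now prove Theorem \ref{main}. Let $U^M(t,t')$ be the propagator of $\partial_t=\partial\cdot B_{\le M}$. In Steps 1 and 2, $s$ and $\varepsilon$ range over all admissible values, and $p<\infty$ is arbitrary.

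\emph{Step 1: bounds for the propagators.} Definition \ref{field} is invariant under translation and reversal of time, so we may start \eqref{opeq} at any fixed time $t'$. Apply Proposition \ref{apriori} to the first operator in \eqref{twoops}, with $\Theta=\jD^{-\varepsilon}$ restricted to finitely many Fourier modes. For $2p\varepsilon>d$, the norm $\|\Theta\|_{\Sch_{2p}}$ is bounded independently of the restriction. The operator norm is dominated by the Schatten norm. Hence, uniformly in $M$ and $t'\in[0,T]$,
\begin{equation}\label{forward}
\Big\|\sup_{t'\le t\le T}\|U^M(t,t')\|_{H^{s+\varepsilon}\to H^s}\Big\|_{L^p(\Omega)}\lesssim1.
\end{equation}
Taking $\Theta$ of rank one gives, for smooth deterministic $w_{\mathrm{in}}$,
\begin{equation}\label{rankone}
\Big\|\sup_{0\le t\le T}\|U^M(t,0)w_{\mathrm{in}}\|_{H^s}\Big\|_{L^p(\Omega)}\lesssim\|w_{\mathrm{in}}\|_{H^s}.
\end{equation}

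For fixed $t$, the function $\phi(\tau)=U^M(t,t-\tau)^*\phi_0$ solves
\[
\partial_\tau\phi=-\sum_jA_j(X_{\le M}(t-\tau))^*\partial_j\phi.
\]
The matrices $-A_j^*$ also satisfy \eqref{spec}. So Proposition \ref{apriori} for the second operator in \eqref{twoops} gives, uniformly in $M$ and $t\in[0,T]$,
\begin{equation}\label{backward}
\Big\|\sup_{0\le t'\le t}\|U^M(t,t')^*\|_{H^{1+s+\varepsilon}\to H^{1+s}}\Big\|_{L^p(\Omega)}\lesssim1.
\end{equation}

\emph{Step 2: convergence.} Fix $t'$, and let
\[
D^M(t)=U^{2M}(t,t')-U^M(t,t')=\int_{t'}^tU^{2M}(t,\tau)\,(\partial\cdot B_{2M}(\tau))\,U^M(\tau,t')\,d\tau.
\]
We have $\|\partial\cdot B_{2M}\|_{L^2\to H^{-1}}\lesssim M^{-\alpha}$. Use \eqref{forward} and the dual of \eqref{backward}, both with $s=0$ and $\varepsilon=1$. For each fixed $t$, they show that $\|D^M(t)\|_{H^1\to H^{-2}}$ is $\lesssim M^{-\alpha}$ in $L^p(\Omega)$. By the equation and \eqref{forward}, $\sup_t\|\partial_tD^M(t)\|_{H^1\to H^{-1}}$ is bounded in $L^p(\Omega)$. Passing through a grid of times with spacing $M^{-\alpha/2}$, we get
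\[
\Big\|\sup_{t'\le t\le T}\|D^M(t)\|_{H^1\to H^{-2}}\Big\|_{L^p(\Omega)}\lesssim M^{-\alpha/2}.
\]

Choose $s'$ with $s<s'<\min(s+\frac\varepsilon2,\alpha-\frac12)$. Interpolate the last bound, with a small weight, against \eqref{forward} for $H^{s'+\varepsilon/4}\to H^{s'}$. We find $c>0$ such that
\begin{equation}\label{rate}
\Delta_M(t'):=\sup_{t'\le t\le T}\|U^{2M}(t,t')-U^M(t,t')\|_{H^{s+\varepsilon}\to H^s}\quad\text{satisfies}\quad\|\Delta_M(t')\|_{L^p(\Omega)}\lesssim M^{-c},
\end{equation}
uniformly in $t'$.

\emph{Step 3: existence.} Put
\[
C_*=C+\sum_M\big(\Delta_M(0)+\|\Delta_M\|_{L^2([0,T])}\big),
\]
where the deterministic constant $C$ accounts for $U^1$. By \eqref{rate} and Minkowski's inequality, $C_*$ has finite moments of all orders. On the event $C_*<\infty$, the functions
\[
w^M(t)=U^M(t,0)w_{\mathrm{in}}+\int_0^tU^M(t,t')F(t')\,dt'
\]
converge in $C([0,T];H^s)$ for all data as in part (1), and the limit obeys \eqref{mainest}. The limit solves \eqref{sys}, because
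\begin{equation}\label{mult}
\|A_j(X)-A_j(X_{\le M})\|_{H^s\to H^s}\lesssim\sum_{K>M}K^{|s|-\alpha}\lesssim M^{-\beta}.
\end{equation}
This proves (1).

By Fatou's lemma, \eqref{rankone} passes to the limit for smooth data. Approximating $w_{\mathrm{in}}\in H^s$ by smooth functions then gives a Cauchy sequence of solutions in $L^p(\Omega;C([0,T];H^s))$. This proves (3).

\emph{Step 4: uniqueness.} For rational $t\in[0,T]$ and $\phi_0$ in the Fourier basis, let $\phi^M(t')=U^M(t,t')^*\phi_0$. By \eqref{backward} with $-s$ in place of $s$,
\[
\sum_MM^{-\beta}\sup_{0\le t'\le t}\|\phi^M(t')\|_{H^{1-s}}<\infty\qquad\text{almost surely}.
\]
Let $\Sigma$ be the event on which $C_*<\infty$ and these countably many sums are all finite.

On $\Sigma$, let $w\in L^1([0,T];H^s)$ be any solution with $w_{\mathrm{in}}=0$ and $F=0$. We test the equation against the smooth function $\phi^M$ and use \eqref{mult}:
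\begin{align*}
|\langle w(t),\phi_0\rangle|&=\Big|\int_0^t\sum_j\big\langle(A_j(X)-A_j(X_{\le M}))w,\ \partial_j\phi^M\big\rangle\,dt'\Big|\\
&\lesssim M^{-\beta}\|w\|_{L^1H^s}\sup_{0\le t'\le t}\|\phi^M(t')\|_{H^{1-s}}.
\end{align*}
The right side tends to $0$ as $M\to\infty$. Since $w$ is continuous in $H^{s-1}$, we conclude that $w=0$. This proves (2). \qed

\begin{rem}
The solution does not depend on the way the medium is smoothed. Let $X^\delta$ be the convolution of $X$ with a compactly supported mollifier of width $\delta\sim1/M$. Grouping all scales $L\ge M$ into one shows that $X^\delta$ satisfies Definition \ref{field} uniformly in $\delta$. Also $|X^\delta-X_{\le M}|\lesssim M^{-\alpha}$. So the argument of Step 2 applies to the difference of the two propagators, and the solutions with coefficients $A_j(X^\delta)$ converge to $w$ in probability.
\end{rem}

\section{Gaussian fields and sharpness}\label{examples}
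\subsection{Proof of Theorem \ref{gauss}}
\emph{Step 1: decomposition.} We use the method of Bauerschmidt \cite{Ba}, one component of $X$ at a time. Let $\nu=\alpha+\frac{d+1}2$ and $\lambda=(1+\tau^2+|k|^2)^{1/2}$, where $(\tau,k)\in\R\times\Z^d$. Choose an even Schwartz function $\phi\ge0$, not identically zero, whose Fourier transform is supported in $[-1,1]$. Then
\[
\lambda^{-2\nu}=c\int_0^\infty y^{2\nu}\phi(y\lambda)\,\frac{dy}y.
\]
Let $F_1$ be the part of this integral over $y\ge\frac12$. For $L\ge2$, let $F_L$ be the part over $[\frac1{2L},\frac1L]$. We may realize $X$ as a sum of independent stationary Gaussian fields $X_L$ with spectral densities $F_L$.

For fixed $k$, the function $\tau\mapsto\phi(y\lambda)$ is entire of exponential type at most $y$. By the Paley--Wiener theorem, for $L\ge2$ the covariance of $X_L$ vanishes at time lags $|t|\ge1/L$. Moreover $F_L\lesssim_aL^{-2\nu}(1+\lambda/L)^{-a}$ for every $a>0$. Hence $\E|\partial^\gamma X_L|^2\lesssim_\gamma L^{2|\gamma|-2\alpha}$.

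\emph{Step 2: truncation.} Choose $\alpha'$ with $|s|+\frac12<\alpha'<\alpha$, and $p$ with $(\alpha-\alpha')p>d+2$. We use Gaussian moment bounds and Sobolev embedding on cubes of side $1/L$. They provide constants $c_\gamma>0$ such that
\[
\mathcal N_{L,j}=\sum_\gamma c_\gamma L^{-|\gamma|}\sup_{|Lt-j|\le1,\ x\in\T^d}|\partial^\gamma X_L(t,x)|\qquad\text{satisfies}\qquad\E\,\mathcal N_{L,j}^p\le L^{d-\alpha p}.
\]
For $H\ge1$, with $\theta$ as in \eqref{windows}, define
\[
\widetilde X_L=\sum_{j\in\Z}\theta(Lt-j)\,\mathbf 1_{\{\mathcal N_{L,j}\le HL^{-\alpha'}\}}\,X_L.
\]
These fields are independent, and they have mean zero by the symmetry $X_L\mapsto-X_L$. They satisfy Definition \ref{field} with order $\alpha'$ and $\rho=5$. By Markov's inequality, $\sum_L\widetilde X_L=X$ on $[0,T]\times\T^d$ outside an event of probability
\[
\lesssim H^{-p}\sum_LL^{d+1-(\alpha-\alpha')p}\lesssim H^{-p}.
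\]
Apply Theorem \ref{main} to $\sum_L\widetilde X_L$, and let $H\to\infty$. \qed

\subsection{Proof of Theorem \ref{sharp}}
As in \cite{CDS}, only one scale is active at a time. The growth is computed with Pr\"ufer variables, as in \cite{PF}.

\emph{Step 1: the field.} Fix an integer $a>\max(1/\alpha,1/(1-2\alpha))$. For $k\ge1$ put
\[
L_k=2^{a^k},\qquad\epsilon_k=\tfrac12L_k^{-\alpha},\qquad\nu=\tfrac\pi4,\qquad h_k=\nu/L_k.
\]
Let $n_k$ be the largest multiple of $4$ with $n_kh_k\le2^{-k}$. Take a nonzero $\phi\in C_c^\infty((0,1))$ with $0\le\phi\le1$, and independent uniform signs $\eta_{k,j}$. Define
\[
X_{L_k}(t)=\epsilon_k\sum_{0\le j<n_k}\eta_{k,j}\,\phi\Big(\frac{t-2^{-k}}{h_k}-j\Big),
\]
and let $X_L=0$ for all other $L$. This is a multiscale field of order $\alpha$. The piece $X_{L_k}$ is supported in $[2^{-k},2^{1-k}]$, so $|X|\le\frac12$.

Let $u_k$ solve $u_k''+L_k^2(1+X)u_k=0$ with $u_k(0)=0$ and $u_k'(0)=1$. Write $u_k'+iL_ku_k=\varrho e^{i\theta}$ with $\varrho>0$.

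\emph{Step 2: growth on the $k$-th interval.} We drop the index $k$. On the $j$-th cell use the rescaled time $\tau\in[0,1]$. The equation becomes
\[
\partial_\tau\log\varrho=-\tfrac12\nu\epsilon\eta_j\phi\sin2\theta,\qquad\partial_\tau\theta=\nu+\nu\epsilon\eta_j\phi\sin^2\theta.
\]
Let $\theta_j$ be the angle at the start of the cell. Then
\[
\theta(\tau)=\theta_j+\nu\tau+\nu\epsilon\eta_j\int_0^\tau\phi(\tau')\sin^2(\theta_j+\nu\tau')\,d\tau'+O(\epsilon^2).
\]
Substituting this, the increment of $\log\varrho$ over the cell is
\[
\epsilon\eta_jg_1(\theta_j)+\epsilon^2\big(c_0+g_2(\theta_j)\big)+O(\epsilon^3),\qquad c_0=\frac{\nu^2}8\Big|\int_0^1\phi(\tau)e^{2i\nu\tau}\,d\tau\Big|^2>0.
\]
Here $g_1$ is bounded, and $g_2$ is a linear combination of $e^{\pm2i\theta}$ and $e^{\pm4i\theta}$.

Since $\theta_{j+1}=\theta_j+\frac\pi4+O(\epsilon)$, the sum of four consecutive values $g_2(\theta_j)$ is $O(\epsilon)$. The terms $\epsilon\eta_jg_1(\theta_j)$ are martingale differences. By Azuma's inequality, their sum is at least $-\frac14c_0n\epsilon^2$, except with probability at most $e^{-cn\epsilon^2}$. For large $k$ we have $n_k\epsilon_k^2\sim2^{-k}L_k^{1-2\alpha}$. By the Borel--Cantelli lemma, almost surely for all large $k$, $\log\varrho$ increases by at least $c\,2^{-k}L_k^{1-2\alpha}$ on $[2^{-k},2^{1-k}]$.

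\emph{Step 3: the other intervals.} For $t\le2^{-k}$ we have
\[
|\partial_t\log\varrho|\le L_k|X|\le L_kL_{k+1}^{-\alpha}\le1.
\]
For $t\ge2^{1-k}$ we use the energy $|u_k'|^2+L_k^2(1+X)u_k^2$, which is comparable to $\varrho^2$. Its logarithmic derivative is $\lesssim|X'|\lesssim L_{k-1}=L_k^{1/a}$, and it vanishes for $t\ge1$. Since $1/a<1-2\alpha$, both effects are negligible. Almost surely, for all large $k$ and all $t\ge2^{1-k}$,
\[
|u_k'(t)|+L_k|u_k(t)|\ge\exp\big(c\,2^{-k}L_k^{1-2\alpha}\big).
\]

Now take the smooth datum $u_1(x)=\sum_k\exp(-L_k^{(1-2\alpha)/2})\cos(L_kx_1)$. For any solution in $C^1([0,T];\mathcal D')$, the Fourier coefficient at frequency $(L_k,0,\dots,0)$ equals $\frac12\exp(-L_k^{(1-2\alpha)/2})u_k(t)$. At each $t>0$, these coefficients and their time derivatives are not polynomially bounded in $L_k$. So no such solution exists. \qed

\end{document}
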